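\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{subsec}[theorem]{}
\newtheorem*{definition*}{Definition}

\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\kbar}{{\overline{k}}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\kM}{\mathrm{k}}
\newcommand{\Ft}{\widetilde{F}}
\newcommand{\Tt}{\widetilde{T}}
\newcommand{\Ut}{\widetilde{U}}
\newcommand{\Fl}{(\mathrm{F}'_\ell)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Val}{Val}
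\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\UPic}{UPic}
\DeclareMathOperator{\ab}{ab}

\title[Serre's Conjecture II over fields of type (F)]
{Serre's Conjecture II and the elementary obstruction over fields of type (F)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a field of characteristic $0$ and cohomological dimension at most $2$
which is algebraic over a field of type (F), for instance a field with finitely
generated absolute Galois group. We prove Serre's Conjecture II over $k$ for groups
of all types, including $E_8$. We deduce that the elementary obstruction is the only
obstruction to the existence of a $k$-point on a homogeneous space of a connected
linear group with connected stabilizers. Over an arbitrary field of characteristic $0$
and cohomological dimension at most $2$, it follows that any finitely many Galois
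automorphisms have a common fixed point on any torsor under a simply connected group.
\end{abstract}
\maketitle

\section*{Introduction}

The letter $k$ is reserved for fields of characteristic $0$, and $\ell$ is a prime
number. We choose an algebraic closure $\kbar$ of $k$.

To a smooth geometrically integral $k$-variety $X$, Borovoi and van Hamel \cite{BvH}
attach a class
\[
e(X)\in\Ext^1(\UPic(\overline X),\kbar^\times).
\]
It is a form of the elementary obstruction of Colliot-Th\'el\`ene and Sansuc
\cite{CTS}: it is zero exactly when $\kbar^\times\to\kbar(X)^\times$ has a
Galois-equivariant retraction \cite[Lemma 2.12]{BvH}, and in particular when
$X(k)\neq\emptyset$. For a torsor $X$ under a connected linear group over a $p$-adic
field, they show that conversely $e(X)=0$ implies $X(k)\ne\emptyset$
\cite[Prop.~5.7]{BvH}.

Over which fields does this converse hold? By \cite[Thm.~5.5]{BvH}, it holds if and
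only if $H^1(k,G)=1$ for every semisimple simply connected $k$-group $G$. Serre's
Conjecture II predicts this vanishing whenever $\cd(k)\le2$.

The conjecture is known for the classical groups and for $G_2$ and $F_4$
\cite{MS}, \cite{BP}, and for quasi-split groups without factors of type $E_8$;
see \cite{Gi19}. For groups of all types it has been proved over particular fields.
These include $p$-adic and totally imaginary number fields (Kneser, Harder,
Chernousov), two-dimensional strictly henselian fields \cite{CTGP}, function fields of
complex surfaces \cite{dJHS} and of curves over PAC fields \cite{Starr}, and complete
discretely valued fields \cite{GILA}. Each of these fields comes with valuations or with
a geometric model, and the proofs use them.

In this paper we prove the conjecture, for all groups, under a hypothesis that
provides neither. Recall that $k$ is \emph{of type} (F) if it has finitely many
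extensions of each degree \cite[III.4]{Serre}. Following Rapinchuk \cite{Ra}, a field
$F$ of characteristic $\neq\ell$ is \emph{of type} $\Fl$ if $E^\times/E^{\times\ell}$
is finite for every finite separable extension $E/F$. Type (F) implies type $\Fl$ for
all $\ell$, but not conversely \cite{FJ}, \cite{Ra}.

\begin{definition*}
A field is \emph{$\ell$-admissible} if it is algebraic over a subfield of type $\Fl$.
It is \emph{admissible} if it is $\ell$-admissible for every $\ell$.
\end{definition*}

Thus in characteristic $0$ a field whose absolute Galois group is topologically
finitely generated is admissible, and so are all its algebraic extensions.

\begin{introtheorem}[Theorem \ref{thm:serre}]\label{i:serre}
Assume that $\cd(k)\le2$ and that $k$ is $\ell$-admissible for $\ell=2,3,5$. Then
$H^1(k,G)=1$ for every semisimple simply connected $k$-group $G$. In particular,
Serre's Conjecture II holds over all fields of type \textup{(F)} of characteristic $0$.
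\end{introtheorem}

\subsection*{Homogeneous spaces}

\begin{introtheorem}[Theorem \ref{thm:elem}]\label{i:elem}
Let $k$ be admissible, with $\cd(k)\le 2$. Let $X$ be a homogeneous space of a connected
linear $k$-group, with connected geometric stabilizers. Then $X(k)\ne\emptyset$ if and
only if $e(X)=0$.
\end{introtheorem}

This has a consequence for \emph{every} field of cohomological dimension $2$.

\begin{introcorollary}
Let $\cd(k)\le2$. Let $X$ be a homogeneous space as in Theorem \ref{i:elem} with
$e(X)=0$, for example a torsor under a simply connected group. Then any finitely many
elements of $\Gal(\kbar/k)$ have a common fixed point in $X(\kbar)$.
\end{introcorollary}

\begin{proof}
Their fixed field $k'$ is of type (F), and $\cd(k')\le2$. An equivariant retraction
remains equivariant for a subgroup, so $e(X_{k'})=0$. Apply Theorem \ref{i:elem}.
\end{proof}

\subsection*{Brauer groups}

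We deduce Theorems \ref{i:serre} and \ref{i:elem} from two results on fields, by means
of theorems of \cite{Gi01}, \cite{CTGP} and \cite{BCTS} that are recalled in
\ref{ss:quoted}.

\begin{introtheorem}[Theorem \ref{thm:index}]\label{i:index}
If $k$ is $\ell$-admissible and $\cd_\ell(k)\le2$, then index equals exponent for every
$\ell$-primary Brauer class over every finite extension of $k$.
\end{introtheorem}

The second result needs no bound on $\cd(k)$.

\begin{introtheorem}[Corollary \ref{cor:solv}]
If $k$ is admissible, then its maximal solvable extension has cohomological dimension at
most $1$. Hence every homogeneous space of a connected linear $k$-group has a point in a
solvable extension of $k$.
\end{introtheorem}

For admissible fields this answers the question of Tits whether a group of type $E_8$
splits over a solvable extension (see \cite{CGR}).

We do not prove Conjecture II in general. Our route cannot do so, since Merkurjev has
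constructed fields of cohomological dimension $2$ over which index and exponent differ.

\subsection*{Valuations}

The length $\len(\alpha)$ of a class $\alpha\in K_2(K)/\ell$ is the least number of
symbols whose sum is $\alpha$. Everything rests on the following statement.

\begin{introtheorem}[Theorem \ref{thm:loc}]
Let $K$ be an $\ell$-admissible field which is not formally real, and let
$0\ne\alpha\in K_2(K)/\ell$. There is a valuation $v$ of $K$ such that $\alpha$ keeps its
length over the henselization at $v$, and such that either $v$ has residue
characteristic $\ell$ or $\alpha$ is ramified at $v$.
\end{introtheorem}

The first step, in Section \ref{sec:forms}, produces valuations on a field with finitely
many $\ell$-th power classes. Pstr\k{a}gowski \cite{Ps} has recently proved Efrat's
elementary type conjecture, which describes the maximal pro-$\ell$ Galois group of such
a field, and his proof also constructs valuations. We claim no priority for their
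existence. We give a complete proof of the form we need, which concerns lengths.
Topologies attached to multiplicative subgroups go back to Koenigsmann (see
\cite{DHK}). The use of Ramsey theory for subgroups of finite index is due to
Bergelson--Shapiro \cite{BS} and Turnwald \cite{Tu}; see also \cite{IL}. The passage from
infinitesimals to finite intersections of valuation rings is modelled on work of Johnson
\cite{Jo}.

One pro-$\ell$ quotient does not suffice for our purposes, because the splitting field
of a maximal torus of $E_8$ is in general not solvable. We have to control Brauer groups
of arbitrary finite extensions of an infinite radical extension of $k$, and such fields
may have infinitely many power classes. This is done in Sections \ref{sec:loc} and
\ref{sec:index}.

\section{Preliminaries}

\begin{subsec}{\it Symbols.}
For a field $F$ put $\kM_1(F)=F^\times/F^{\times\ell}$ and $\kM_2(F)=K_2(F)/\ell$. The
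latter is the quotient of $\kM_1(F)\otimes\kM_1(F)$ by the elements $x\otimes(1-x)$. We
have $\{x,-x\}=0$ and $\{x,y\}=-\{y,x\}$. The length of a class does not increase under
field extension, and $\len(0)=0$. If $F$ contains a primitive $\ell$-th root of unity,
which we indicate by $\mu_\ell\subset F$, then $\kM_2(F)\simeq\Br(F)[\ell]$, and symbols
correspond to cyclic algebras of degree $\ell$ \cite{MS}.
\end{subsec}

\begin{subsec}{\it Valuations.}
Valuations have arbitrary rank and may be trivial; our reference is \cite{EP}. We write
$O_v$, $\mm_v$, $\kappa_v$, $\Gamma_v$ for the ring, maximal ideal, residue field and
value group of a valuation $v$ of $F$. We write $F_v^h$ for the henselization, and
$\alpha_v$ for the image of $\alpha\in\kM_2(F)$ in $\kM_2(F^h_v)$.

Nontrivial valuations which define different topologies are independent, and the
approximation theorem applies to them. A composite valuation is henselian if and only if
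both its constituents are. If $F$ is not formally real, then neither is $\kappa_v$: scale
a nontrivial zero of a sum of squares and reduce it.

Let $\Val(F)$ be the set of valuation rings of $F$. It is a closed subset of
$\{0,1\}^F$, hence a compact space. For $a\in F$, each of the conditions $a\in O_v$,
$a\in O_v^\times$, $a\in\mm_v$ defines an open and closed subset. For an extension $K/F$
the restriction map $\Val(K)\to\Val(F)$ is continuous and surjective.
\end{subsec}

\begin{lemma}\label{lem:closed}
For $\alpha\in\kM_2(F)$, the set
$Z(\alpha)=\{O_v\in\Val(F)\mid \len(\alpha_v)=\len(\alpha)\}$
is closed, and it has an element which is minimal for inclusion.
\end{lemma}

\begin{proof}
Suppose that $\len(\alpha_v)<\len(\alpha)$. The henselization of $O_v$ is a directed
union of standard \'etale neighbourhoods. So the length already drops over a subfield
$F(\theta)$ of $F_v^h$, where the minimal polynomial $f$ of $\theta$ satisfies
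\[
f\in O_v[X],\qquad f(0)\in\mm_v,\qquad f'(0)\in O_v^\times.
\]
The same conditions hold for all $w$ in a neighbourhood of $v$. For such $w$ the
polynomial $f$ has a root in $F^h_w$, so $\len(\alpha_w)<\len(\alpha)$. Thus $Z(\alpha)$
is closed.

The set $Z(\alpha)$ contains the trivial valuation ring. The intersection of a chain of
valuation rings is the limit of that chain in $\Val(F)$, so Zorn's lemma applies.
\end{proof}

\begin{lemma}\label{lem:tame}
Let $(H,v)$ be a henselian field of residue characteristic $\ne\ell$. Lifting of units
defines a homomorphism $\iota\colon\kM_2(\kappa_v)\to\kM_2(H)$, with the following
properties.
\begin{enumerate}
\item[(i)] $\len(\iota\beta)=\len(\beta)$ for all $\beta$.
\item[(ii)] If $\Gamma_v=\ell\Gamma_v$, then $\iota$ is surjective.
\item[(iii)] If $\Gamma_v\neq\ell\Gamma_v$, $\mu_\ell\subset H$ and $\cd_\ell(H)\le2$,
then every element of $\kM_2(H)$ is a symbol.
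\end{enumerate}
\end{lemma}

\begin{proof}
Hensel's lemma gives $1+\mm_v\subset H^{\times\ell}$, hence an exact sequence
\[
0\to\kM_1(\kappa_v)\to\kM_1(H)\to\Gamma_v/\ell\Gamma_v\to0.
\]
This defines $\iota$ and proves (ii).

Choose a linear retraction $s\colon\kM_1(H)\to\kM_1(\kappa_v)$. We claim that
$\{s(x),s(1-x)\}=0$ for all $x\ne0,1$. This is clear if $x$ and $1-x$ are units. If one
of them lies in $\mm_v$, the other is an $\ell$-th power. If $x\notin O_v$, then $1-x$
and $-x$ have the same class. So $s$ induces a left inverse of $\iota$ which takes
symbols to symbols, and (i) follows.

For (iii), put $r=\dim\Gamma_v/\ell\Gamma_v$. By ramification theory, an $\ell$-Sylow
subgroup of the absolute Galois group of $H$ is a split extension of one for $\kappa_v$
by $\Zz_\ell^r$. Hence $r\le2$ and $\cd_\ell(\kappa_v)\le 2-r$; see
\cite[I.4.1, Prop.~22]{Serre}. If $r=1$, then $\kM_2(\kappa_v)=0$. Choose $\pi$ with
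$v(\pi)\notin\ell\Gamma_v$. Since $\{\pi,\pi\}=\{\pi,-1\}$, every class has the form
$\{\pi,u\}$. If $r=2$, then $\kM_1(\kappa_v)=0$, so $\kM_1(H)$ has a basis $\pi,\pi'$ and
every class has the form $\{\pi^i,\pi'\}$.
\end{proof}

If $v$ has residue characteristic $\ne\ell$, we call $\alpha\in\kM_2(F)$ \emph{ramified
at} $v$ when $\alpha_v$ is not in the image of $\iota$. By (ii), this forces
$\Gamma_v\ne\ell\Gamma_v$.

\begin{lemma}\label{lem:stable}
If $F$ is of type $\Fl$, so are its finite extensions and its residue fields of
characteristic $\neq\ell$. If $K$ is $\ell$-admissible, so are its algebraic extensions
and its residue fields of characteristic $\ne\ell$.
\end{lemma}

\begin{proof}
A purely inseparable extension does not change $\kM_1$, which settles the case of finite
extensions. A finite separable extension $\kappa'$ of a residue field of $F$ is a residue
field $\kappa_w$ of a finite extension $E/F$, obtained by lifting a minimal polynomial.
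Then $\kM_1(\kappa')$ is a quotient of the subgroup $O_w^\times/O_w^{\times\ell}$ of
$\kM_1(E)$. The second assertion follows, because an algebraic extension of valued
fields induces an algebraic extension of residue fields.
\end{proof}

\section{Steinberg forms and $V$-topologies}\label{sec:forms}

In this section $F$ is a field of characteristic $\ne\ell$ with $\kM_1(F)$ finite.

\begin{subsec}
A \emph{Steinberg form} on a field is a linear form $\varphi$ on its $\kM_2$. We write
$\varphi(x,y)$ for $\varphi(\{x,y\})$. The \emph{radical} of $\varphi$ is the group of
all $x$ such that $\varphi(x,y)=0$ for every $y$. If $p$, $q$ and $z=p+q$ are nonzero,
then expanding $\varphi(p/z,q/z)=0$ gives
\begin{equation}\label{eq:st}
\varphi(p+q,\,-q/p)=\varphi(p,q).
\end{equation}

Let $\varphi\ne0$ be a Steinberg form on $F$, with radical $T$. Then $T$ is a proper
subgroup of finite index in $F^\times$. The field $F$ is infinite, because $K_2$ of a
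finite field is zero. For a nonempty finite set $S\subset F^\times$ put
\[
U_S=\{x\in F\mid 1+sx\in T\text{ for all }s\in S\}.
\]
\end{subsec}

\begin{lemma}\label{lem:sumprod}
There is a finite set $A\subset F^\times$ such that $1+x+y\in T$ and $1+xy\in T$ for all
$x,y\in U_A$.
\end{lemma}

\begin{proof}
Choose a finite set $B\subset F^\times\smallsetminus T$ which generates $F^\times/T$.
It is nonempty. Put
\[
A=\{1,-1\}\cup\{\,b,\ -b^{-1},\ 1-b,\ 1-b^{-1}\mid b\in B\,\},
\]
and let $x,y\in U_A$.

For $b\in B$ put $c=(1-b)^{-1}$, so that $(1-c)^{-1}=1-b^{-1}$. Write $1+x+y=p+q$ with
\[
p=c+x\in cT,\qquad q=1-c+y\in(1-c)T.
\]
Then $-q/p\in bT$. In particular $-q/p\ne1$, so $1+x+y\neq0$. By \eqref{eq:st} we have
$\varphi(1+x+y,b)=\varphi(c,1-c)=0$. This holds for all $b\in B$, so $1+x+y\in T$.

For the product we may assume that $y\ne0$. For $b\in B\cup\{1\}$ write $1+xy=p+q$ with
\[
p=1+by\in T,\qquad q=-by(1-b^{-1}x)\in-byT.
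\]
Then $-q/p\in byT$. These cosets are not all trivial, so $1+xy\ne0$. By \eqref{eq:st} we
have $\varphi(1+xy,by)=0$. Subtracting the relation for $b=1$, we get
$\varphi(1+xy,b)=0$ for all $b\in B$.
\end{proof}

We fix such a set $A$ and write $U=U_A$.

\begin{lemma}\label{lem:HJ}
For every $S$ there is a finite set $P\subset F\times F^\times$ with the following
property. For each $y\in F$ there is $(c,t)\in P$ such that $y+c\ne0$ and
$t/(y+c)\in U_S$. In particular, $U_S\ne\{0\}$.
\end{lemma}

\begin{proof}
Put $S_0=S\cup\{0\}$. By the Hales--Jewett theorem \cite{HJ} there is an $N$ such that
every colouring of $S_0^N$ with $[F^\times:T]+1$ colours has a monochromatic
combinatorial line. Since $F$ is infinite, we can choose $t_1,\dots,t_N\in F$ such that
no nonempty subsum vanishes. The map $(s_i)\mapsto\sum s_it_i$ sends each combinatorial
line onto a set $c+tS_0$ with $t\neq0$. Let $P$ be the set of these pairs $(c,t)$.

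Given $y$, colour $(s_i)$ by the coset of $y+\sum s_it_i$ modulo $T$, using the extra
colour when this element is $0$. We obtain $(c,t)\in P$ such that all elements of
$y+c+tS_0$ have the same colour. There are at least two of them, so it is not the extra
colour. Hence $1+st/(y+c)\in T$ for all $s\in S$.
\end{proof}

\begin{subsec}\label{ss:top}{\it The topology of a form.}
Lemma \ref{lem:sumprod} gives
\[
U_{AS}+U_{AS}\subset U_S,\qquad U\cdot U_{AS}\subset U_S.
\]
Also $U_{cS}=c^{-1}U_S$ for $c\in F^\times$. So the sets $U_S$ form a basis of
neighbourhoods of $0$ for a ring topology $\tau_\varphi$ on $F$, in which $T$ is open. It
is Hausdorff, since $x\notin U_{\{-1/x\}}$ for $x\neq 0$. It is not discrete, by Lemma
\ref{lem:HJ}. Inversion is continuous, because
\[
1+s\bigl((1+x)^{-1}-1\bigr)=\frac{1+(1-s)x}{1+x}.
\]
The set $U$ is bounded, and so the sets $\varepsilon U$, for $\varepsilon\in F^\times$,
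also form a basis at $0$.

A non-discrete Hausdorff field topology is a \emph{$V$-topology} if for each
neighbourhood $W$ of $0$ there is another one, $W'$, such that $xx'\in W'$ implies
$x\in W$ or $x'\in W$. By the theorem of D\"urbaum--Kowalsky and Fleischer
\cite[Appendix~B]{EP}, such a topology comes from a nontrivial valuation or from an
archimedean absolute value. The topology $\tau_\varphi$ is a $V$-topology as soon as
\begin{equation}\label{eq:V}
\text{there is $\delta\ne0$ such that $\delta y\in U$ or $\delta/y\in U$
for every $y\ne0$.}
\end{equation}
Indeed, if $x\notin\varepsilon U$, then \eqref{eq:V} with $y=x/(\delta\varepsilon)$ gives
$\eta/x\in U$, where $\eta=\delta^2\varepsilon$. So for $W=\varepsilon U$ it suffices to
choose $W'$ with $\eta^2\notin W'\cdot U\cdot U$, which is possible because $U$ is
bounded.
\end{subsec}

\begin{lemma}\label{lem:split}
Let $w_1,\dots,w_m$ be pairwise independent nontrivial valuations of a field $L$. Let
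$\psi$ be a Steinberg form on $L$ whose radical contains an intersection of
$w_j$-neighbourhoods of $1$, one for each $j$. Then $\psi=\sum_j\psi_j$, where $\psi_j$
is a Steinberg form with $w_j$-open radical.
\end{lemma}

\begin{proof}
Choose nonzero proper ideals $\mathfrak a_j\subset O_{w_j}$ such that the radical
contains $\bigcap_j(1+\mathfrak a_j)$. Put
$W_j=L^\times/(1+\mathfrak a_j)L^{\times\ell}$. By approximation, the map
$L^\times\to\prod_j L^\times/(1+\mathfrak a_j)$ is surjective. So $\psi$ is a bilinear
form on $\bigoplus_jW_j$.

Let $R_j\subset W_j\times W_j$ be the set of classes of pairs $(z,1-z)$. It contains
$W_j\times0$, since every class has a representative in $\mathfrak a_j$. By symmetry it
contains $0\times W_j$. By approximation, any family of pairs $(u_j,u'_j)\in R_j$ comes
from a single $z\in L\smallsetminus\{0,1\}$, so that $\psi(\sum u_j,\sum u_j')=0$.

Take $(u,0)$ at the index $i$, $(0,u')$ at an index $j\ne i$, and $(0,0)$ elsewhere. This
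shows that $W_i$ and $W_j$ are orthogonal. Now take any element of $R_j$ at $j$, and
$(0,0)$ elsewhere. This shows that the restriction of $\psi$ to $W_j$ pulls back to a
Steinberg form $\psi_j$ on $L$.
\end{proof}

\begin{proposition}\label{prop:forms}
If $F$ is not formally real, then every Steinberg form on $F$ is a sum of forms each of
whose radicals is open for some nontrivial valuation of $F$.
\end{proposition}

\begin{proof}
Let $\varphi\ne0$ be as above. Let $I$ be the set of nonempty finite subsets of
$F^\times$. Choose an ultrafilter on $I$ containing all the sets
$\{S\mid S\supset S_1\}$, for $S_1\in I$. Let $\Ft$, $\Tt$, $\Ut$ be the corresponding
ultrapowers of $F$, $T$, $U$. Since $\kM_1(F)$ is finite, \L o\'s's theorem shows that
$\kM_1(F)=\kM_1(\Ft)$, and that the pairs $(x,1-x)$ represent the same pairs of classes
in both fields. Hence $\kM_2(F)=\kM_2(\Ft)$, and the radical of $\varphi$ in $\Ft$ is
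$\Tt$. Put
\[
J=\{x\in\Ft\mid 1+sx\in\Tt\text{ for all }s\in F\},\qquad
R=\{y\in\Ft\mid yJ\subset J\}.
\]
A family of nonzero elements $x_S\in U_S$ defines a nonzero element $\varepsilon$ of $J$.
Lemmas \ref{lem:sumprod} and \ref{lem:HJ} remain true in $\Ft$, with the same sets $A$
and $P$. By the first, $J$ is an $F$-subspace and $R$ is a subring containing $F$ and
$\Ut$. We have $R\ne\Ft$, since $-1\notin J$. By the second, with $S=A$, there is a
finite set $C\subset F$ such that
\begin{equation}\label{eq:R}
\text{for each $y\in\Ft$ there is $c\in C$ with $y+c\neq 0$ and $(y+c)^{-1}\in R$.}
\end{equation}

Let $\mm$ be a maximal ideal of $R$. Take $y\in\Ft^\times$ and $z=(y+c)^{-1}\in R$. If
$z\notin\mm$, then $y\in R_\mm$. If $z\in\mm$, then $y^{-1}=z/(1-cz)\in R_\mm$. So
$R_\mm$ is a valuation ring of $\Ft$. It is nontrivial, because $R$ has fraction field
$\Ft\ne R$ and hence $\mm\neq0$.

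The ring $R$ has fewer than $|C|$ maximal ideals. Otherwise choose distinct ones $\mm_c$,
for $c\in C$, and $y\in R$ with $y+c\in\mm_c$ for all $c$; this contradicts
\eqref{eq:R}.

Thus $\Tt$ contains $1+\varepsilon R=\bigcap_\mm(1+\varepsilon R_\mm)$, a finite
intersection. Choose one valuation $w_j$ for each of the distinct topologies defined by
the rings $R_\mm$. Lemma \ref{lem:split} gives $\varphi=\sum\varphi_j$, where the radical
of $\varphi_j$ in $\Ft$ is $w_j$-open.

Consider a nonzero $\varphi_j$ as a form on $F$, and let $U_j\subset F$ be the set $U$
attached to it. The ultrapower of $U_j$ is a $w_j$-neighbourhood of $0$, so it contains
$\delta O_{w_j}$ for some $\delta\ne0$. Therefore \eqref{eq:V} holds for $\varphi_j$ in
$\Ft$, and by \L o\'s's theorem it holds in $F$. So $\tau_{\varphi_j}$ is a
$V$-topology. The radical of $\varphi_j$ is a proper open subgroup containing
$F^{\times\ell}$. If the topology were archimedean, the completion would be $\Cc$,
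because $F$ is not formally real, and $F^{\times\ell}$ would be dense. Hence
$\tau_{\varphi_j}$ comes from a valuation.
\end{proof}

\begin{lemma}\label{lem:hens}
Let $v$ be a nontrivial valuation of $F$, and $T\supset F^{\times\ell}$ a $v$-open
subgroup of $F^\times$. There is a nontrivial coarsening $w$ of $v$ such that
$F^\times\to\kM_1(F_w^h)$ is surjective with open kernel, and such that every Steinberg
form whose radical contains $T$ factors through $\kM_2(F)\to\kM_2(F_w^h)$.
\end{lemma}

\begin{proof}
Write $H=F_w^h$. For the last assertion it suffices to show two more things: the kernel
of $F^\times\to\kM_1(H)$ lies in $T$; and for $z\in H\smallsetminus\{0,1\}$ there is
$z'\in F$ such that $(z',1-z')$ and $(z,1-z)$ have the same classes in $\kM_1(H)$.

If $v$ has a coarsening of rank one, take it for $w$. Then $F$ is dense in $H$, and
$H^{\times\ell}$ is open. The kernel is the closure of $F^{\times\ell}$ in $F^\times$,
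and all the assertions follow.

Otherwise the nonzero prime ideals of $O_v$ have intersection $0$, so they form a basis
at $0$. Choose one, $\pp$, with $1+\pp\subset T$ and $\ell\notin\pp$, and let
$O_w=(O_v)_\pp$. Since $H/F$ is immediate, we have
$\kM_1(H)=F^\times/(1+\pp)F^{\times\ell}$. Given $z$, we may assume by symmetry that
$w(z)\ge w(1-z)$. Any $z'\in F$ with $w(z-z')>w(z)$ then has the required property.
\end{proof}

\begin{proposition}\label{prop:finite}
Assume that $F$ is not formally real, and let $0\ne\alpha\in\kM_2(F)$. Then
$\len(\alpha_w)=\len(\alpha)$ for some nontrivial valuation $w$ of $F$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:forms}, the dual of $\kM_2(F)$ is spanned by finitely many forms
whose radicals are open for valuation topologies. Group these forms by topology, and
apply Lemma \ref{lem:hens} to the intersection of the radicals in each group. We obtain
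pairwise independent nontrivial valuations $w_1,\dots,w_m$ such that
\[
\kM_2(F)\to\prod_j\kM_2(F^h_{w_j})\ \text{ is injective},\qquad
F^\times\to\prod_j\kM_1(F^h_{w_j})\ \text{ is surjective};
\]
the surjectivity follows by approximation. Put $n=\len(\alpha)$, and suppose that each
$\alpha_{w_j}$ is a sum of $n-1$ symbols. Lifting the entries of these symbols
simultaneously to $F^\times$, we write $\alpha$ as a sum of $n-1$ symbols. This is a
contradiction.
\end{proof}

\section{The Localization Theorem}\label{sec:loc}

Let $0\ne\alpha\in\kM_2(K)$. We call a valuation $v$ of $K$ \emph{essential} for $\alpha$
if $\len(\alpha_v)=\len(\alpha)$, and either $\kappa_v$ has characteristic $\ell$ or
$\alpha$ is ramified at $v$.

\begin{theorem}\label{thm:loc}
Let $K$ be an $\ell$-admissible field which is not formally real. Then every nonzero
element of $\kM_2(K)$ has an essential valuation.
\end{theorem}

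Say that a field has \emph{property} (L) if every nonzero class in its $\kM_2$ keeps its
length over the henselization at some nontrivial valuation.

\begin{lemma}\label{lem:min}
Let $E$ be a field all of whose residue fields of characteristic $\neq\ell$, including
$E$ itself, have property \textup{(L)}. Then every nonzero $\alpha\in\kM_2(E)$ has an
essential valuation.
\end{lemma}

\begin{proof}
Let $O_v$ be a minimal element of $Z(\alpha)$; see Lemma \ref{lem:closed}. Suppose that
$v$ is not essential. Then $\kappa=\kappa_v$ has characteristic $\ne\ell$, and
$\alpha_v=\iota\beta$ for some $\beta\in\kM_2(\kappa)$. By Lemma \ref{lem:tame}(i) we
have $\len(\beta)=\len(\alpha)$. Choose a nontrivial valuation $w$ of $\kappa$ with
$\len(\beta_w)=\len(\beta)$, and let $O_u\subsetneq O_v$ be the inverse image of $O_w$.

Let $H$ be the unramified extension of $E^h_v$ with residue field $\kappa^h_w$. The image
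of $\alpha$ in $\kM_2(H)$ is $\iota\beta_w$, and its length is $\len(\alpha)$, again by
Lemma \ref{lem:tame}(i). But $H$ is henselian for the composite of $v$ and $w$, so it
contains $E_u^h$. Hence $O_u\in Z(\alpha)$, contrary to the minimality of $O_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
If $K$ is of type $\Fl$, the theorem follows from Lemma \ref{lem:stable}, Proposition
\ref{prop:finite} and Lemma \ref{lem:min}.

Next we show that any $K$ as in the theorem has property (L). Let
$\alpha=\sum_{i=1}^n\{a_i,b_i\}$, where $n=\len(\alpha)>0$, and put
\[
\Sigma=\{\ell,a_1,b_1,\dots,a_n,b_n\}\subset K^\times.
\]
Choose a subfield $F$ of type $\Fl$ over which $K$ is algebraic. After a finite extension
we may assume that $F$ contains $\Sigma$ and is not formally real. For each finite
extension $E$ of $F$ in $K$, let $\alpha^E=\sum_i\{a_i,b_i\}\in\kM_2(E)$. This class has
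length $n$. Consider the closed set
\[
Y_E=\{O\in\Val(K)\mid O\cap E\in Z(\alpha^E)\ \text{ and }\ \Sigma\not\subset O^\times\}.
\]
By the first case, $\alpha^E$ has an essential valuation. The elements of $\Sigma$ cannot
all be units for it. Extending it to $K$, we see that $Y_E\neq\emptyset$. If
$E\subset E'$, then $Y_{E'}\subset Y_E$. By compactness there is a valuation ring $O_v$
which lies in every $Y_E$.

The valuation $v$ is nontrivial, because some element of $\Sigma$ is not a unit. The
field $K_v^h$ is the directed union of the henselizations of the fields $E$, and over
each of these our class has length $n$. So $\len(\alpha_v)=n$, and $K$ has property (L).

By Lemma \ref{lem:stable}, this conclusion applies to every residue field of $K$ of
characteristic $\neq\ell$. A second application of Lemma \ref{lem:min} completes the
proof.
\end{proof}

\section{Index, exponent, and cohomological dimension}\label{sec:index}

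We begin with valuations of residue characteristic $\ell$. Arguments like the following
one go back to Pop \cite{Pop}.

\begin{lemma}\label{lem:dich}
Let $F$ be a field of characteristic $0$, complete for a valuation $w$ of rank one and
residue characteristic $\ell$. If $\kM_1(F)$ is finite, then either $F$ is a finite
extension of $\Qq_\ell$, or $\cd_\ell(F)\le1$.
\end{lemma}

\begin{proof}
Write $O=O_w$, and normalize $w(\ell)=1$. Suppose that $w$ is discrete, with uniformizer
$\pi$. An $\ell$-th power which lies in $1+\pi O$ lies in $1+\pi^2O$. So the elements
$1+a\pi$, where $a$ runs through representatives of the residue field, have distinct
classes in $\kM_1(F)$. Hence the residue field is finite, and $F$ is finite over
$\Qq_\ell$.

Now suppose that $\Gamma_w$ is dense in $\Rr$. For $x\in O$ put
$\delta(x)=\sup_{c\in F}w(x-c^\ell)$; only the elements $c\in O$ matter. We have
\[
\delta(d^\ell x)=\ell w(d)+\delta(x)\quad(0\ne d\in O),\qquad
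\delta(1+x)=\delta(x)\quad\text{if }\delta(x)<1.
\]
The second equality holds because $(1+c)^\ell\equiv1+c^\ell$ modulo $\ell O$. By the
first, units with the same class in $\kM_1(F)$ have the same value of $\delta$. If
$\delta(x)<1$, then $\delta$ takes infinitely many values on the units $1+d^\ell x$ with
$0<\ell w(d)<1-\delta(x)$. This is impossible, so $\delta\ge1$ on $O$.

Choose $\varpi$ with $0<\ell w(\varpi)<1$. Every $x\in O$ can be written as
$c^\ell+\varpi^\ell x'$ with $c,x'\in O$. Iterating, we get
\[
x\equiv(c_0+\varpi c_1+\dots+\varpi^Nc_N)^\ell\pmod{\ell O}
\]
for large $N$. Thus $F$ is a perfectoid field. Its absolute Galois group is that of a
field of characteristic $\ell$ \cite[Thm.~3.7]{Sch}, so $\cd_\ell(F)\le1$.
\end{proof}

\begin{lemma}\label{lem:wild}
Let $(H,v)$ be an $\ell$-admissible henselian field of characteristic $0$ and residue
characteristic $\ell$, with $\mu_\ell\subset H$.
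\begin{enumerate}
\item[(i)] If $\Gamma_v=\ell\Gamma_v$, then $\kM_2(H)=0$.
\item[(ii)] If $\cd_\ell(H)\le2$, then every element of $\kM_2(H)$ is a symbol.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $v$ have rank one, and let $\alpha\in\kM_2(H)$. Then $\alpha$ comes from a
subfield $F$ of type $\Fl$ which contains $\mu_\ell$, and $F_v^h\subset H$. The completion
$\widehat F$ has the same absolute Galois group as $F^h_v$, hence the same $\kM_1$ and
$\kM_2$. Moreover, $\kM_1(\widehat F)$ is a quotient of $\kM_1(F)$. By Lemma
\ref{lem:dich}, either $\kM_2(F^h_v)=0$, or $\widehat F$ is a local field and
$\kM_2(F_v^h)$ has order $\ell$. In both cases $\alpha$ is a symbol, whatever the
cohomological dimension of $H$. If $\widehat F$ is local and $\Gamma_v=\ell\Gamma_v$, then
$H$ contains a finite extension of $F_v^h$ whose ramification index is divisible by
$\ell$. By local class field theory this extension kills $\Br(F^h_v)[\ell]$, so
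$\alpha=0$.

In general we may replace $v$ by the coarsening attached to the smallest prime ideal of
$O_v$ containing $\ell$. Let $v_0$ be the valuation with ring $O_v[1/\ell]$. It is
henselian. Its residue field $H_0$ has characteristic $0$, is $\ell$-admissible, and
carries a henselian valuation of rank one and residue characteristic $\ell$, induced by
$v$.

If $\Gamma_{v_0}\ne\ell\Gamma_{v_0}$, then the hypothesis of (i) fails, and (ii) is Lemma
\ref{lem:tame}(iii). Otherwise $\iota\colon\kM_2(H_0)\to\kM_2(H)$ is surjective, and we
apply the rank one case to $H_0$. For (i), note that the value group of $H_0$ is a convex
subgroup of $\Gamma_v$, and so is $\ell$-divisible if $\Gamma_v$ is.
\end{proof}

\begin{theorem}\label{thm:index}
If $k$ is $\ell$-admissible and $\cd_\ell(k)\le2$, then index equals exponent for every
$\ell$-primary Brauer class over every finite extension $K$ of $k$.
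\end{theorem}

\begin{proof}
Let $\alpha\in\Br(K)$ have exponent $\ell$. An extension of degree prime to $\ell$ does
not change its index, so we may assume that $\mu_\ell\subset K$ and regard $\alpha$ as an
element of $\kM_2(K)$. The field $K$ is not formally real: for odd $\ell$ it contains
$\mu_\ell$, and for $\ell=2$ it has finite $2$-cohomological dimension.

By Theorem \ref{thm:loc}, $\alpha$ has an essential valuation $v$. We have
$\cd_\ell(K_v^h)\le2$. So $\alpha_v$ is a symbol, by Lemma \ref{lem:wild}(ii) if the
residue characteristic is $\ell$, and by Lemma \ref{lem:tame}(iii) otherwise. Hence
$\len(\alpha)=\len(\alpha_v)=1$, and $\alpha$ has index $\ell$.

If $\alpha$ has exponent $\ell^r$, then $\ell^{r-1}\alpha$ is split by an extension of
degree $\ell$. Over this extension the exponent of $\alpha$ divides $\ell^{r-1}$, and we
conclude by induction on $r$.
\end{proof}

\begin{theorem}\label{thm:cd}
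Let $K$ be an $\ell$-admissible field of characteristic $0$ which is not formally real.
If every valuation of $K$ has $\ell$-divisible value group, then $\cd_\ell(K)\le1$.
\end{theorem}

\begin{proof}
Let $L$ be a finite extension of $K(\mu_\ell)$. The value group of any valuation of $L$
is torsion free and has an $\ell$-divisible subgroup of finite index, so it is
$\ell$-divisible. Suppose that $0\ne\alpha\in\kM_2(L)$, and let $v$ be an essential
valuation for $\alpha$. If $\kappa_v$ has characteristic $\ell$, this contradicts Lemma
\ref{lem:wild}(i). Otherwise it contradicts Lemma \ref{lem:tame}(ii).

So $\Br(L)[\ell]=0$ for all such $L$. Passing to the limit, we get $H^2(P,\Zz/\ell)=0$ for
an $\ell$-Sylow subgroup $P$ of the absolute Galois group of $K$. This means that
$\cd_\ell(K)\le1$.
\end{proof}

\begin{corollary}\label{cor:solv}
Let $k$ be admissible, and let $K$ be its maximal solvable extension. Then $\cd(K)\le1$,
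and every homogeneous space of a connected linear $k$-group has a $K$-point. If $k$
contains all roots of unity, the same holds for its maximal abelian extension.
\end{corollary}

\begin{proof}
In both cases the field contains $\sqrt{-1}$ and all radicals of elements of $k$. So each
of its value groups is the divisible hull of a value group of $k$, and Theorem
\ref{thm:cd} applies for every $\ell$. The assertion on homogeneous spaces now follows
from the theorems of Steinberg and Springer \cite[III.2.3, III.2.4]{Serre}.
\end{proof}

\section{Conjecture II and the elementary obstruction}

\begin{subsec}\label{ss:quoted}
We shall use three published results. In each of them $k$ is any field of characteristic
$0$ with $\cd(k)\le2$.
\begin{enumerate}
\item[(A)] (\cite[Thm.~1.2]{CTGP}, based on \cite{MS}, \cite{BP}, \cite{Gi01}.)
Suppose that index equals exponent for $2$-primary and $3$-primary Brauer classes over all
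finite extensions of $k$. Then $H^1(k,G)=1$ for every semisimple simply connected
$k$-group $G$ without factors of type $E_8$.
\item[(B)] (Gille \cite{Gi01}, extending work of Harder and Chernousov; see also
\cite{Gi19}.) Let $G$ be the split group of type $E_8$, and let $k'/k$ be cyclic of degree
$2$, $3$ or $5$. Then the map $H^1(k,G)\to H^1(k',G)$ has trivial kernel.
\item[(C)] (\cite[Thm.~3.8]{BCTS}.) Suppose that over every finite extension of $k$, index
equals exponent for all Brauer classes and all torsors under semisimple simply connected
groups are trivial. Let $X$ be a homogeneous space of a connected linear $k$-group, with
connected geometric stabilizers. If $\kbar^\times\to\kbar(X)^\times$ has an equivariant
retraction, then $X(k)\ne\emptyset$.
\end{enumerate}
\end{subsec}

The next lemma is known; we include its short proof.

\begin{lemma}\label{lem:E8}
Let $K$ be a field of characteristic $0$ with $\cd_\ell(K)\le1$ for $\ell=2,3,5$, and let
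$G$ be the split group of type $E_8$. Then $H^1(K,G)=1$.
\end{lemma}

\begin{proof}
By \cite[Thm.~11.1]{St}, every class comes from $H^1(K,T)$ for some maximal $K$-torus
$T\subset G$. Let $M$ be the character module of $T$, and $\Phi\subset M$ the set of
roots. The Galois-equivariant map
\[
M\to\Zz[\Phi]\to M,\qquad x\mapsto\sum_{a\in\Phi}\langle x,a^\vee\rangle\,a,
\]
commutes with the Weyl group and has trace $480$. Hence it is multiplication by $60$. So
multiplication by $60$ on $T$ factors through a quasi-trivial torus, and it kills
$H^1(K,T)$. On the other hand, for $\ell=2,3,5$ the group $H^1(K,T)/\ell$ embeds in
$H^2(K,T[\ell])=0$. Therefore $H^1(K,T)=0$.
\end{proof}

\begin{theorem}\label{thm:serre}
Assume that $\cd(k)\le2$ and that $k$ is $\ell$-admissible for $\ell=2,3,5$. Then
$H^1(k,G)=1$ for every semisimple simply connected $k$-group $G$.
\end{theorem}

\begin{proof}
The hypotheses pass to finite extensions of $k$. So by Shapiro's lemma we may assume that
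$G$ is absolutely almost simple. If $G$ is not of type $E_8$, apply Theorem
\ref{thm:index} and (A). The split group of type $E_8$ is its own automorphism group. If
its $H^1$ is trivial, it is therefore the only $k$-group of this type. So we may assume
that $G$ is split of type $E_8$.

By a \emph{tower} we mean a chain $k=k_0\subset k_1\subset\dots\subset k_n\subset\kbar$ in
which each step is cyclic of degree $2$, $3$ or $5$. The compositum of the top fields of
two towers is again the top field of a tower. So the union $K$ of all towers is a field.
It contains $\mu_4$, $\mu_3$ and $\mu_5$, and by Kummer theory $K^\times$ is divisible by
$2$, $3$ and $5$. Hence so are all value groups of $K$. Theorem \ref{thm:cd} gives
$\cd_\ell(K)\le1$ for $\ell=2,3,5$, and Lemma \ref{lem:E8} gives $H^1(K,G)=1$.

Thus a given class $\xi\in H^1(k,G)$ becomes trivial over the top field $k_n$ of some
tower. Each $k_i$ has cohomological dimension at most $2$. Applying (B) to the extensions
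$k_n/k_{n-1},\dots,k_1/k_0$ in turn, we find that $\xi$ is trivial.
\end{proof}

\begin{theorem}\label{thm:elem}
Assume that $\cd(k)\le2$, and let $G$ be a connected linear $k$-group. Suppose that one of
the following holds:
\begin{enumerate}
\item[(i)] $k$ is $\ell$-admissible for $\ell=2,3,5$, and $X$ is a torsor under $G$;
\item[(ii)] $k$ is admissible, and $X$ is a homogeneous space of $G$ with connected
geometric stabilizers.
\end{enumerate}
Let $Y$ be a smooth compactification of $X$. Then the following are equivalent: $X$ has a
$k$-point; $Y$ has a zero-cycle of degree $1$; $e(Y)=0$; $e(X)=0$.
\end{theorem}

\begin{proof}
Each condition implies the next, by \cite[Prop.~2.2.2]{CTS} and
\cite[Lemma 2.12, Cor.~2.17]{BvH}. Assume that $e(X)=0$.

In case (i), let $G^{\mathrm{sc}}$ be the simply connected cover of the derived group of
the reductive quotient of $G$. There is an exact sequence
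\[
H^1(k,G^{\mathrm{sc}})\to H^1(k,G)\xrightarrow{\ \ab^1\ }H^1_{\ab}(k,G);
\]
see \cite[(3.10.1)]{Bo}. By \cite[Thm.~5.5]{BvH} we have $\ab^1([X])=-e(X)=0$. The first
term is trivial by Theorem \ref{thm:serre}, so $X$ has a $k$-point.

In case (ii), Theorems \ref{thm:index} and \ref{thm:serre} show that $k$ satisfies the
hypotheses of (C). Hence again $X(k)\neq\emptyset$.
\end{proof}

\begin{thebibliography}{BCTS}

\bibitem[BP]{BP} E. Bayer-Fluckiger and R. Parimala, \emph{Galois cohomology of the
classical groups over fields of cohomological dimension $\le2$}, Invent. Math. 122 (1995).

\bibitem[BS]{BS} V. Bergelson and D. B. Shapiro, \emph{Multiplicative subgroups of finite
index in a ring}, Proc. Amer. Math. Soc. 116 (1992).

\bibitem[Bo]{Bo} M. Borovoi, \emph{Abelian Galois cohomology of reductive groups}, Mem.
Amer. Math. Soc. 132 (1998), no.~626.

\bibitem[BCTS]{BCTS} M. Borovoi, J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov,
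\emph{The elementary obstruction and homogeneous spaces}, Duke Math. J. 141 (2008).

\bibitem[BvH]{BvH} M. Borovoi and J. van Hamel, \emph{Extended Picard complexes and linear
algebraic groups}, J. reine angew. Math. 627 (2009). Numbering as in the preprint of
December 2006.

\bibitem[CGR]{CGR} V. Chernousov, P. Gille and Z. Reichstein, \emph{Resolving $G$-torsors
by abelian base extensions}, J. Algebra 296 (2006).

\bibitem[CTGP]{CTGP} J.-L. Colliot-Th\'el\`ene, P. Gille and R. Parimala, \emph{Arithmetic
of linear algebraic groups over $2$-dimensional geometric fields}, Duke Math. J. 121
(2004).

\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La descente sur les
vari\'et\'es rationnelles, II}, Duke Math. J. 54 (1987).

\bibitem[dJHS]{dJHS} A. J. de Jong, X. He and J. M. Starr, \emph{Families of rationally
simply connected varieties over surfaces and torsors for semisimple groups}, Publ. Math.
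IH\'ES 114 (2011).

\bibitem[DHK]{DHK} K. Dupont, A. Hasson and S. Kuhlmann, \emph{Definable valuations induced
by multiplicative subgroups and NIP fields}, arXiv:1704.02910.

\bibitem[EP]{EP} A. J. Engler and A. Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem[FJ]{FJ} A. Fehm and F. Jahnke, \emph{Fields with almost small absolute Galois
group}, arXiv:1404.3343.

\bibitem[Gi01]{Gi01} P. Gille, \emph{Cohomologie galoisienne des groupes quasi-d\'eploy\'es
sur des corps de dimension cohomologique $\le2$}, Compositio Math. 125 (2001).

\bibitem[Gi19]{Gi19} P. Gille, \emph{Groupes alg\'ebriques semi-simples en dimension
cohomologique $\le2$}, Lecture Notes in Math. 2238, Springer, 2019.

\bibitem[GILA]{GILA} P. Gille, D. Izquierdo and G. Lucchini Arteche, \emph{Central simple
algebras, Milnor $K$-theory and homogeneous spaces over complete discretely valued fields
of dimension $2$}, arXiv:2501.01403.

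\bibitem[HJ]{HJ} A. W. Hales and R. I. Jewett, \emph{Regularity and positional games},
Trans. Amer. Math. Soc. 106 (1963).

\bibitem[IL]{IL} B.-H. Im and M. Larsen, \emph{Some applications of the Hales--Jewett
theorem to field arithmetic}, arXiv:1202.1185.

\bibitem[Jo]{Jo} W. Johnson, \emph{Dp-finite fields V: topological fields of finite
weight}, arXiv:2004.14732.

\bibitem[MS]{MS} A. S. Merkurjev and A. A. Suslin, \emph{$K$-cohomology of Severi--Brauer
varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\bibitem[Pop]{Pop} F. Pop, \emph{Galoissche Kennzeichnung $p$-adisch abgeschlossener
K\"orper}, J. reine angew. Math. 392 (1988).

\bibitem[Ps]{Ps} P. Pstr\k{a}gowski, \emph{The Elementary Type Conjecture is true},
arXiv:2612.34634.

\bibitem[Ra]{Ra} I. A. Rapinchuk, \emph{A generalization of Serre's condition \textup{(F)}
with applications to the finiteness of unramified cohomology}, arXiv:1708.00318.

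\bibitem[Sch]{Sch} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem[Se]{Serre} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[Sta]{Starr} J. M. Starr, \emph{Rationally simply connected varieties and pseudo
algebraically closed fields}, arXiv:1704.02932.

\bibitem[Ste]{St} R. Steinberg, \emph{Regular elements of semisimple algebraic groups},
Publ. Math. IH\'ES 25 (1965).

\bibitem[Tu]{Tu} G. Turnwald, \emph{Multiplicative subgroups of finite index in a division
ring}, Proc. Amer. Math. Soc. 120 (1994).

\end{thebibliography}
\end{document}
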